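\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\subset}{\subseteq}
\newcommand{\C}{\mathbb C}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{\emph{Step #1.} #2}\ }

\begin{document}
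\title{The classification of primitive orthogonal quantum reflection groups in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Banica and Speicher initiated the study of the compact quantum groups $S_n\subset G\subset O_n^+$. Those whose intertwiners are spanned by partitions, the easy ones, were classified by Raum and Weber. We drop the easiness assumption. For large $n$, we show that the projective version of a primitive quantum group $S_n\subset G\subset O_n^+$ is monoidally equivalent to one of seven explicit quantum groups. The same list classifies all primitive quantum subgroups of $O_n^+$ generated by reflections. We also prove a quantum version of Jordan's theorem: a primitive quantum permutation group of large degree which contains a transposition is $S_n^+$ or a twist of $S_n$.
\end{abstract}

\maketitle

\section*{Introduction}

Wang's quantum groups $O_n^+$ and $S_n^+$ are the free versions of the orthogonal and the symmetric group. A compact matrix quantum group with $S_n\subset G\subset O_n^+$ is called \emph{homogeneous}. Its intertwiners are linear combinations of partitions. Banica and Speicher \cite{BS} singled out the \emph{easy} quantum groups, whose intertwiner spaces are spanned by partitions, and Raum and Weber \cite{RW} completed their classification. There are thirteen non-hyperoctahedral cases and uncountably many hyperoctahedral ones.

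Easiness is an assumption of method. It makes the problem combinatorial, but natural examples such as anticommutative twists do not satisfy it. One would like to know whether it hides any essentially new quantum groups. In the classical theory, the relevant feature of $S_n$ is that it is generated by reflections. Imprimitive reflection groups come in families, whereas in large dimension the only primitive compact real ones are $O_n$ and $S_{n+1}$; see \cite{Mi,ST} for finite groups.

We prove the quantum counterpart. We call $G\subset O_n^+$ \emph{primitive} if its adjoint action on $M_n(\C)$ preserves no nontrivial $*$-subalgebra, and we write $PG$ for its projective version.

\begin{theoremintro}\label{ThA}
There is $n_0$ with the following property. Let $n\geq n_0$ and let $G\subset O_n^+$ be primitive. Assume that $G$ contains $S_n$, or that $G$ is generated by reflections. Then $PG$ is monoidally equivalent to one of
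\[PO_n^+,\quad S_{n+1}^+,\quad PU_n,\quad PO_n,\quad PSO_n,\quad PSp_n,\quad S_{n+1}.\]
All seven cases occur.
\end{theoremintro}

Here $Sp_n\subset U_n$, with $n$ even. Thus such a quantum group is either free or, projectively, a twist of a classical group. In particular $G=O_n^+$ as soon as the sixth moment of its main character is $5$. For homogeneous quantum groups we obtain a trichotomy, parallel to the one in \cite{RW}.

\begin{theoremintro}\label{ThB}
Let $n$ be large and $S_n\subset G\subset O_n^+$. Then exactly one of the following holds.
\begin{itemize}
\item[(i)] The fundamental representation is reducible. Then $G\subset B_n^{\#+}$, and Theorem \ref{ThA} applies to the summand of dimension $n-1$.
\item[(ii)] It is irreducible and $G$ is not primitive. Then $G\subset H_n^+$, possibly after conjugation by the reflection along $(1,\ldots,1)$, and $(u_{ij}^2)$ generates $S_n$ or $S_n^+$.
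\item[(iii)] $G$ is primitive, and $PG$ is as in Theorem \ref{ThA}.
\end{itemize}
\end{theoremintro}

The same methods give the analogue of Jordan's theorem on permutation groups.

\begin{theoremintro}\label{ThC}
Let $N$ be large and let $G\subset S_N^+$ contain a transposition. If $G$ preserves no unital $*$-subalgebra of $\C^N$ other than $\C$ and $\C^N$, then $G=S_N^+$ or $G$ is monoidally equivalent to $S_N$.
\end{theoremintro}

We do not compute $n_0$. Nor do we list the individual twists, or the quantum groups in cases (i) and (ii) of Theorem \ref{ThB}.

The proof rests on a parity rule. If $G$ contains the reflection along $v$, then every invariant tensor involves $v$ an even number of times. Hence each leg of such a tensor is correlated with another leg. This bounds the moments of the main character by Gaussian or by Poisson moments. A positivity argument shows that the correlation cannot pass through a long Temperley--Lieb interval, so $G$ is either free or has a new intertwiner on few legs. Skein theory and the integrality of dimensions turn this intertwiner into an exact crossing. Finally, the reflection forces the crossing to be natural for all intertwiners of $G$.

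Section \ref{S1} fixes the notation, and Section \ref{S2} reviews earlier work and the results we quote. Section \ref{S3} separates the Gaussian from the Poisson case. Section \ref{S4} contains the criterion for freeness. The two cases are treated in Sections \ref{S5} and \ref{S6}, and the three theorems are deduced in Section \ref{S7}.

\section{Quantum groups containing a reflection}\label{S1}

\subsection{Representations}

Let $G\subset O_n^+$ have fundamental representation $u$ on $V=\C^n$, Haar trace $h$ and main character $\chi=\sum u_{ii}$. Put $F_k=\Fix(V^{\ot k})$ and $m_k=\dim F_k=h(\chi^k)$. The cyclic shift $\rho$ preserves $F_k$. We identify intertwiners with fixed vectors by bending legs. We write $\|\cdot\|$ for the Hilbert--Schmidt norm, $\|\cdot\|_\infty$ for the operator norm, and $d_\gamma$ for the dimension of $\gamma$.

We identify $V\ot V$ with $M_n=M_n(\C)$, acted on by $a\mapsto u(a\ot1)u^*$. This representation generates $PG$. If $V$ is irreducible, the spaces $\End_G(V^{\ot k})$ form a shaded subfactor planar algebra of modulus $n$, the \emph{planar algebra of $G$}. It determines $\Rep PG$.

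We will constantly use the following fact. The reduced density matrix of a fixed vector on a cyclic interval of legs is an intertwiner.

\begin{definition}
The quantum group $G$ is \emph{primitive} if $\C1$ and $M_n$ are the only invariant unital $*$-subalgebras of $M_n$. It \emph{contains} $g\in O_n$ if $u\mapsto g$ defines a character of its Hopf $*$-algebra; then $g$ acts in every representation and commutes with all intertwiners. It is \emph{generated by reflections} if the trivial representation is the only irreducible one in which all reflections contained in $G$ act trivially.
\end{definition}

\subsection{The parity rule}

Let $V$ be irreducible and let $G$ contain $r=1-2p$, where $p$ projects onto a real unit vector $v$. Write $p_i$ for $p$ acting on the $i$-th leg. A vector $\xi\in F_k$ is fixed by $r^{\ot k}$, so it is supported where $\sum p_i$ is even. Therefore
\begin{equation}\label{parity}
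\frac1n\|\xi\|^2=\|p_1\xi\|^2\leq\sum_{j\neq1}\|p_1p_j\xi\|^2 .
\end{equation}
The same holds if the other legs carry other representations in which $r$ is a reflection.

Put $x=\sum v_iv_ju_{ij}$. The projection onto $F_k$ is $(\mathrm{id}\ot h)(u^{\ot k})$. Hence the trace of the compression of $\prod_{i\in I}p_i$ to $F_k$ is $h(y_1\cdots y_k)$, with $y_i=x$ for $i\in I$ and $y_i=\chi$ otherwise. Let
\[\nu_{a,b}=n\,h(x\chi^ax\chi^b)=\int y^az^b\,d\nu(y,z).\]
Here $\nu$ is the joint spectral measure of left and right multiplication by $\chi$ at the unit vector $\sqrt n\,x$. It is symmetric in $y$ and $z$. Summing \eqref{parity} over an orthonormal basis gives
\begin{equation}\label{stein}
m_k\leq\sum_{a+b=k-2}\nu_{a,b}.
\end{equation}

\subsection{Natural crossings}

The next lemma is how classical groups will be recognized.

\begin{lemma}\label{LemSym}
Let a compact quantum group $H$ act faithfully on a finite-dimensional C$^*$-algebra $W$ with multiplication $\mu$, preserving its canonical trace $\tau$. Let $c\in\End_H(W\ot W)$ be a self-adjoint unitary with
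\[\tau\mu c=\tau\mu,\qquad c(1\ot y)=y\ot1,\qquad c(\mu\ot1)=(1\ot\mu)(c\ot1)(1\ot c).\]
Suppose that $c(b_0\ot y)=y\ot b_0$ for all $y$, where $b_0=b_0^*$ lies in no proper invariant unital $*$-subalgebra. Then $\Rep H\cong\Rep K$ for a compact group $K$, and $c$ corresponds to the flip.
\end{lemma}

\begin{proof}
Let $c_k:W\ot W^{\ot k}\to W^{\ot k}\ot W$ be the product of $k$ copies of $c$. Consider the elements $b$ with $c_k(b\ot\xi)=\xi\ot b$ for all $k$ and all $\xi\in\Fix(W^{\ot k})$. They form a unital subalgebra. It is invariant, being an intersection of kernels of intertwiners. It contains the self-adjoint subrepresentation generated by $b_0$, so it equals $W$. Thus $c$ is natural for all fixed vectors. By unitarity it is natural for caps, and hence for all intertwiners. So it defines a unitary symmetry with trivial twist, and the Doplicher--Roberts theorem \cite{DR} applies.
\end{proof}

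\subsection{Asymptotic conventions}

If one of our theorems failed, there would be a sequence of counterexamples with $n\to\infty$. From Section \ref{S3} on, $G$ therefore denotes a sequence of quantum groups with $n\to\infty$. We pass to subsequences freely, and statements are meant for large $n$. For numbers or tensors, $a\approx b$ means $\|a-b\|=o(\|a\|)$.

\section{The history of the problem}\label{S2}

\subsection{Beyond the easy case}

Non-easy homogeneous quantum groups were found by Maassen \cite{Ma} and by Gromada and Weber \cite{GW}. Classification results without easiness concern particular intervals or classes. The group-theoretical class was described in \cite{RW2}, and $O_n$ is maximal in $O_n^*$ \cite{BBCC}. Maximality of $S_n$ in $S_n^+$ was shown for $n=4,5$ in \cite{BB,Ba3}. For general $n$, it was shown for small easiness level and for low moments in \cite{Ba3,Mc}. For large $n$ it is a special case of Theorem \ref{ThC}. Noncommutative twists of $S_N$ inside $S_N^+$ were constructed by Bichon \cite{Bi}.

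Some of our tools have well-known models. Inequality \eqref{stein} is a form of Stein's method of exchangeable pairs. Recognizing a group from a few moments is the idea of Larsen's alternative. Central states obtained by averaging classical elements appear in \cite{Br,FTW}.

\subsection{Skein theory}

We use three results on subfactor planar algebras $(P_k)$ of modulus $\delta>2$.

\begin{theorem}[Liu \cite{Liu}]\label{Liu}
Let $P$ be generated by a $2$-box, with $\dim P_2=3$. Assume that each of the two triangle diagrams is a linear combination of the other one and of diagrams with at most two generators. Then $P$ is a Bisch--Jones planar algebra (so $\dim P_3\leq12$), or a BMW planar algebra, or $\delta=i(q+q^{-1})/(q-q^{-1})$ for a root of unity $q$.
\end{theorem}

\begin{theorem}[C.~Jones, Liu, Ren \cite{JLR}]\label{JLR}
Let $P$ be generated by an uncappable $3$-box. Consider, in either shading, two generators joined along two strings. Assume that this diagram is a nonzero multiple of its rotation by two points, modulo diagrams with fewer generators. Then $P$ is the HOMFLY-PT planar algebra with parameters $(q,q^M)$, where $M\geq3$ is an integer and $q$ is a root of unity or $q\geq1$. For $q=1$ it is the planar algebra of $U_M$.
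\end{theorem}

\begin{theorem}[V.~Jones {\cite[Theorem 5.1.11]{Jo}}]\label{QT}
Let $P_k$ be Temperley--Lieb for $k\leq3$, with $\dim P_4=15$ and $\dim P_5\leq52$; that is, let $P$ have annular multiplicities $*10$. Then one principal graph has a univalent vertex at depth four, of dimension $\delta^2-2$. The dimensions $d,d'$ at depth four on the other graph satisfy
\[\frac{(d-d')^2}{dd'}=\frac{2+\omega+\bar\omega}{(d+d')^2-1},\]
where $\omega$ is the rotation eigenvalue of the uncappable $4$-box.
\end{theorem}

\subsection{Compact groups}

The last quoted result depends on the classification of finite simple groups. It is not needed for Theorem \ref{ThC}.

\begin{theorem}[Guralnick, Tiep {\cite[Theorem 1.4]{GT}}]\label{GT}
Let $n\geq7$ and let $K$ be $U_n$, $O_n$ or $Sp_n$. A closed subgroup of $K$ with the same value of $\int|\Tr g|^8dg$ as $K$ contains $[K,K]$.
\end{theorem}

\section{The tensor square of the fundamental representation}\label{S3}

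In this section $G$ contains the reflection $r$ and satisfies:
\begin{equation}\tag{$*$}
r\text{ acts nontrivially on every nonzero subrepresentation of }M_n\ominus\C1 .
\end{equation}
Then $V$ is irreducible. Primitivity implies $(*)$, since a subrepresentation on which $r$ is trivial generates an invariant $*$-algebra commuting with $r$.

The $(-1)$-eigenspace of $r$ in $V\ot V$ is $E=(v\ot v^\perp)\oplus(v^\perp\ot v)$. For a subrepresentation $\alpha$ with projection $P_\alpha$, put $f_\alpha=\dim(\alpha\cap E)$ and $w_\alpha=\|P_\alpha(v\ot v)\|^2$. Then
\begin{equation}\label{fw}
f_\alpha=\Tr P_\alpha(p_1+p_2-2p_1p_2)=\frac{2d_\alpha}n-2w_\alpha .
\end{equation}
So $\theta_\alpha=nw_\alpha/d_\alpha$ depends only on the equivalence class of $\alpha$. Let $\Theta\in\End_G(V\ot V)$ act by $\theta_\alpha$ on each irreducible $\alpha$. Then $n\langle a(v\ot v),v\ot v\rangle=\Tr(\Theta a)$ for every intertwiner $a$. We call $\alpha$ \emph{large} if $d_\alpha\geq(\frac12-o(1))n^2$; in this case $\theta_\alpha=O(1/n)$.

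\begin{proposition}\label{PropDich}
One of the following holds.
\begin{itemize}
\item[(G)] \emph{Gaussian case.} All nontrivial irreducible summands of $V\ot V$ are large.
\item[(P)] \emph{Poisson case.} All of them are large except for a single one, $\alpha$. It satisfies $f_\alpha=1$, $w_\alpha\to\frac12$, $d_\alpha\approx n$ and $\rho(P_\alpha)\approx P_\alpha$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\theta$ be the largest value of $\theta_\alpha$ on the nontrivial irreducible summands. Take a nonzero subrepresentation $\beta\perp1$ with invariants $d,f,w$, and put $a=\rho(P_\beta)$. The vector $a(v\ot v)$ has the same norm as the compression $A$ of $P_\beta$ to $v\ot V$ (or to $V\ot v$). Now $A$ is positive, $Av=wv$, and $A|_{v^\perp}$ has rank at most $f$ and trace $d/n-w=f/2$. On the other hand, $\|a\|^2=d$, and $a$ acts by $d/n$ on the trivial summand. Therefore
\begin{equation}\label{key}
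w^2+\frac f4\leq\|A\|^2=\frac1n\Tr(\Theta a^*a)\leq\frac{d^2}{n^3}+\frac{\theta d}n .
\end{equation}

Suppose $\theta\to0$. By \eqref{fw}, inequality \eqref{key} gives $\frac dn(\frac12-\theta-\frac d{n^2})\leq\frac1{16}$, and $(*)$ gives $\frac dn\geq\frac12$. Hence $d\geq n^2/3$, and then $\beta$ is large.

Otherwise $\theta$ is bounded below. Choose an irreducible $\alpha$ with $\theta_\alpha=\theta$. Then $d_\alpha=O(n)$, and \eqref{key} becomes
\[(w-\tfrac12)^2+\tfrac14(f-1)\leq o(1).\]
So $f_\alpha=1$, $w_\alpha\to\frac12$, $d_\alpha\approx n$ and $\theta\to\frac12$.

Let $\theta'$ be the largest value of $\theta_{\alpha'}$ for irreducible $\alpha'\perp1\oplus\alpha$. If $\theta'\to\frac12$, the same computation gives $f_{\alpha\oplus\alpha'}=1$, contradicting $(*)$. So $\theta'$ stays away from $\frac12$. For $\alpha$, both ends of \eqref{key} tend to $\frac12$. This forces $\rho(P_\alpha)\approx\lambda P_\alpha$, and evaluation at $v\ot v$ gives $\lambda\to1$.

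Finally let $\beta\perp1\oplus\alpha$. Then $\rho(P_\beta)$ is orthogonal to $\rho(P_\alpha)$, hence asymptotically orthogonal to $P_\alpha$. So \eqref{key} holds for $\beta$ with $\theta'+o(1)$ in place of $\theta$. By the above, $\theta'$ tends to $0$ or to $\frac12$. It tends to $0$, and all such $\beta$ are large.
\end{proof}

\begin{lemma}\label{LemEps}
If $G$ is primitive and we are in case (P), then $\alpha\cong\epsilon\ot V$ with $\epsilon$ one-dimensional.
\end{lemma}

\begin{proof}
By uniqueness, $\alpha\subset M_n$ is closed under adjoints. So it is an orthogonal representation, in which $r$ is the reflection along a matrix $b\in E$ of rank at most two. Let $M:\alpha\ot\alpha\to M_n\ominus(\C1\oplus\alpha)$ be the product followed by the projection. By primitivity $M\neq0$. Its range consists of large summands, so $\|M\|_\infty=O(\|M\|/n)$.

View $M$ as a fixed vector in $V\ot V\ot\alpha\ot\alpha$. The tensors $p_1p_2M$ and $p_1p_3M$ are corners of the operator $M$. The first has rank at most one. The second is the map $z\mapsto v^*M(z\ot b)$. It has rank at most four, because $v^*zb$ lies in the row space of $b$ and $\dim v^*(\C1\oplus\alpha)\leq2$. Thus \eqref{parity} gives $n\|p_1p_4M\|^2\approx\|M\|^2$.

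Consequently some irreducible $\epsilon\subset\alpha\ot V$ satisfies $d_\epsilon/n\leq(1+o(1))w$, where $w=\|P_\epsilon(b\ot v)\|^2\leq1$. As in \eqref{fw}, the $(-1)$-eigenspace of $r$ in $\epsilon$ has dimension $d_\epsilon/n+d_\epsilon/d_\alpha-2w\leq o(1)$. So it is zero.

Regard $\epsilon$ as a space of operators $V\to\alpha$. The products $z^*z'$ span a subrepresentation of $M_n$ on which $r$ is trivial, so they are scalars. Thus $\epsilon$ has a basis of isometries with orthogonal ranges. Since $d_\alpha<2n$, we get $d_\epsilon=1$, and the claim follows.
\end{proof}

In this situation $\alpha\ot\alpha\cong\bar\alpha\ot\alpha\cong V\ot V$. Hence $\alpha$ realizes $PG$ as a quantum subgroup of $O_n^+$ to which the next proposition applies.

\begin{proposition}\label{PropAlg}
Assume $(*)$ and that $V$ occurs in $V\ot V$. Then $B=\C\oplus V$ is a C$^*$-algebra on which $G$ acts, preserving the canonical trace.
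\end{proposition}

\begin{proof}
We are in case (P) with $\alpha\cong V$. Let $T$ span $F_3$, normalized so that $\overline{T_{ijk}}=T_{kji}$ and $I:=P_\alpha$ has entries $I_{ijkl}=\sum_mT_{ijm}T_{mkl}$. Put $e=\rho(1)$ and
\[\Delta=I-\rho(I)-\frac{1-e}{n-1}.\]
Then $\rho\Delta=-\Delta$ and $\Tr\Delta=0$. So $\Delta$ is orthogonal to $e$ and to $I+\rho(I)\approx2I$. Since the other summands are large, $\|\Delta\|_\infty^2=o(\|\Delta\|^2/n)$. Now $p_1p_2\Delta$, $p_1p_3\Delta$ and, by rotation, $p_1p_4\Delta$ are corners of $\Delta$ of bounded rank. Indeed, $I$ has rank at most two on $v\ot V$ and on $V\ot v$. By \eqref{parity}, $\Delta=0$.

We have $\rho T=\omega T$ for some $\omega$. Hence $T(v,v,\cdot)=\lambda y$ with $y$ a real unit vector and $|\lambda|^2=w_\alpha$. Now $I(v,y,y,v)\geq|\lambda|^2$ and $I(v,v,y,y)=\lambda T(y,y,y)$. Since $\Delta=0$, these numbers differ by $O(1/n)$. So $T(y,y,y)\neq0$ and $\omega=1$.

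On basis vectors, define $e_ie_j=\delta_{ij}1+\sqrt{n-1}\sum_kT_{ijk}e_k$ and $e_i^*=e_i$. The relations $\Delta=0$ and $\rho T=T$ say that $B$ is associative. The coefficient of $1$ is a faithful positive trace. It is the canonical trace because the action is ergodic.
\end{proof}

For later use, the definition of $\Theta$ gives $n\,h(x^4)=\Tr\Theta^2/n$ and $\nu_{a,0}=\Tr(\Theta\ot1|_{F_{a+2}})$. Hence
\begin{align}
\nu_{a,0}&=m_a+o(m_{a+2}),& h(x^4)&=O(n^{-2})&&\text{in case (G)},\label{nuG}\\
\nu_{a,0}&=m_a+\tfrac12m_{a+1}+o(m_{a+2}),& n\,h(x^4)&\to\tfrac14&&\text{if }\alpha\cong V.\label{nuP}
\end{align}

\section{A criterion for freeness}\label{S4}

Let $B$ be a C$^*$-algebra of dimension $\delta^2$ with its canonical trace, and let $H\subset\Aut^+(B)$ act ergodically. The spaces $P_k=\Fix_H(B^{\ot k})$ form a subfactor planar algebra of modulus $\delta$. It is Temperley--Lieb if and only if $H=\Aut^+(B)$ \cite{Ba1,Ba2}. We assume that $H$ contains a classical element $g$ whose trace on $B$ is $t^2$, where
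\[0<t<\delta,\qquad\delta\to\infty,\qquad\lambda:=t/\delta\to1 .\]
This covers $H=PG$ acting on $M_n$, with $\delta=n$ and $t=n-2$. It also covers Proposition \ref{PropAlg}, with $\delta^2=n+1$ and $t^2=n-1$. Put $\kappa=1-\lambda^2$ and $c=\lambda^2\delta$.

Objects are projections in the planar algebra. We write $X$ for a single string and $V_j$ for the Jones--Wenzl object, in either shading. Its dimension is $d_j=U_j(\delta)$, where $U_0=1$, $U_1(y)=y$ and $U_{j+1}=yU_j-U_{j-1}$. Let $m\leq\infty$ be the first level at which $P_m$ is not Temperley--Lieb. Then $V_j$ is irreducible for $j<m$. For finite $m$, the space $L\subset P_m$ of uncappable vectors is nonzero.

The function $\gamma\mapsto\Tr_\gamma(g)/d_\gamma$ defines a central state of $H$ \cite{Br}. It is therefore a cp-multiplier \cite{PV}, that is, a weight zero annular state \cite{GJ}. Let $\Omega_+$ be the cyclic vector of the associated Hilbert annular module. Since $\gamma\mapsto\Tr_\gamma(g)$ is multiplicative, two circles around the hole act on $\Omega_+$ by $t^2$. Put $\Omega_-=t^{-1}X\Omega_+$.

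Closing $a\in\End(\gamma)$ around the hole and pairing with $\Omega_\pm$ gives a trace $a\mapsto\Tr(\phi_\gamma a)$. Here $\phi_\gamma$ is a central contraction, and the partial traces of $\phi_{\gamma X}$ and $\phi_{X\gamma}$ over $X$ equal $t\phi_\gamma$. In particular $\phi_{V_j}$ is the scalar $\phi_j=U_j(t)/U_j(\delta)$ for $j<m$. The recursion for $U_j$ gives $y\frac d{dy}\log(U_{j+1}/U_j)=1+O(y^{-2})$, so
\begin{equation}\label{ratio}
\phi_{j+1}/\phi_j=\lambda^{1+o(1)}\quad\text{and}\quad d_{j+1}/d_j\approx\delta,\quad\text{uniformly in }j .
\end{equation}
We measure the correlation across $V_j$ by
\[C_j=\phi_{XV_jX}-\lambda\,\phi_{XV_j}\ot1-\lambda\,1\ot\phi_{V_jX}+\lambda^2\,1\ot\phi_{V_j}\ot1 .\]
Let $s_j$ be the larger of the values of $\|C_j\|^2/d_j$ for the two shadings.

\begin{lemma}\label{LemSpec}
There are vectors $\zeta_\pm$ in a Hilbert space and a self-adjoint operator $\mathbf X$ of norm at most $\delta$ such that $\|C_j\|^2=\langle U_j(\mathbf X)\zeta_a,\zeta_b\rangle$. Here $a,b$ are the shadings on the two sides of $V_j$. Moreover $s_j\leq s_0\approx\kappa^2$, and $s_j=o(\kappa^2\phi_j^2)$ uniformly for $1\leq j\leq m-3$.
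\end{lemma}

\begin{proof}
Put $\psi(\gamma)=\|\phi_\gamma\|^2$, which is additive in $\gamma$. Expanding the square and taking partial traces gives
\[\|C_j\|^2=\psi(XV_jX)-c\,\psi(XV_j)-c\,\psi(V_jX)+c^2\psi(V_j).\]
Rotating $\phi_{\bar\beta\gamma}$ gives a morphism $F_{\beta\gamma}$ between $\gamma\bar\gamma$ and $\beta\bar\beta$. The matrix $(F_{\beta\gamma})$ is the Gram matrix of the annular tangles in which one labelled string passes around the hole. So it is positive, say $F_{\beta\gamma}=Z_\beta^*Z_\gamma$. Hence the kernel
\[\psi(\bar\beta\gamma)=\|F_{\beta\gamma}\|^2=\Tr(Z_\beta Z_\beta^*Z_\gamma Z_\gamma^*)\]
is positive semidefinite. In its Hilbert space, let $\mathbf X$ be left multiplication by $X$ and let $\zeta_\pm=[X]-c[1]$. The bound $\psi(\gamma)\leq d_\gamma$ gives $\|\mathbf X\|_\infty\leq\delta$. This proves the first assertion and $s_j\leq s_0$.

Put $\psi_j=d_j\phi_j^2$ and $g_j=\psi_{j+1}+\psi_{j-1}-c\psi_j$, with $\psi_{-1}=0$. Then $g_0=0$. For $j\geq1$, the number $\lambda\phi_j$ is the mean of $\phi_{j\pm1}$ with weights $d_{j\pm1}$. So $g_j$ is a variance, and by \eqref{ratio}
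\[g_j=\frac{d_{j+1}d_{j-1}}{\delta d_j}(\phi_{j-1}-\phi_{j+1})^2\approx\kappa^2\psi_{j-1},\qquad\psi_j\approx c\,\psi_{j-1}.\]
For $1\leq j\leq m-3$ we obtain $d_js_j=g_{j+1}+g_{j-1}-cg_j=o(\kappa^2\psi_j)$. For $m\geq3$ we also obtain $s_0=g_1\approx\kappa^2$. The estimate for $s_0$ is asserted, and will be used, only for $m\geq3$.
\end{proof}

Let $\xi\in L$ be a unit vector. For an operator on an interval of its $2m$ strings, write $\langle\cdot\rangle$ for the expectation in $\xi$. The reduced density of $\xi$ on $m+1$ strings is a normalized projection onto one copy of $V_{m-1}$. The reduced density $D$ on $m$ strings lies in $\End(V_m)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\langle C_{m-1}\rangle|^2\leq s_{m-1},\qquad|\langle C_{m-2}\rangle|^2\leq s_{m-2}\,d_{m-2}\|D\|^2 .
\end{equation}
Here $\|D\|^2\leq1/d_{\min}$, where $d_{\min}$ is the smallest dimension of a summand of $V_m$. Frobenius reciprocity gives $d_{\min}\geq d_{m-1}/\delta\approx d_{m-2}$.

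\begin{proposition}\label{PropFree}
Either $H=\Aut^+(B)$ or $m\leq4$. If $m=4$ and $\max(s_2,s_3)\approx\kappa^2$, then $s_3=o(\kappa^2)$.
\end{proposition}

\begin{proof}
Suppose $5\leq m<\infty$, where $m$ may vary along the sequence. Take an interval of $m+1$ strings of a unit vector $\xi\in L$. The expectation of $\phi$ is $\phi_{m-1}$ on this interval and $\phi_j$ on intervals of length $j<m$. Let $C'_{m-2}$ and $C''_{m-2}$ act on its two subintervals of length $m$. In the following sum, the expectations of $\phi$ on these two cancel:
\[\langle C_{m-1}\rangle+\lambda\langle C'_{m-2}\rangle+\lambda\langle C''_{m-2}\rangle=\kappa\phi_{m-1}+2\lambda^2(\lambda\phi_{m-2}-\phi_{m-1})\approx\kappa\phi_{m-1}.\]
By \eqref{CS}, the numbers $s_{m-1}$ and $s_{m-2}$ are not both $o(\kappa^2\phi_{m-1}^2)$.

Let $i\geq2$ be the even one of $m-3$ and $m-4$. For $2\leq|y|\leq\delta$, the quotient $|U_j(y)|/d_j$ decreases in $j$. For $|y|\leq2$ we have $|U_j(y)|\leq j+1$. So for $j\geq i$,
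\[|U_j(y)|/d_j\leq U_i(y)/d_i+2(i+1)/d_i\qquad(|y|\leq\delta).\]
Lemma \ref{LemSpec} now gives $s_j\leq s_i+2(i+1)s_0/d_i$. Since $d_i\phi_i^2\geq(\delta/2)^i$, this is $o(\kappa^2\phi_i^2)$. As $\phi_i\approx\phi_{m-1}$, we have a contradiction.

Let $m=4$, so that $s_1=o(\kappa^2)$. If $\max(s_2,s_3)\approx\kappa^2$, the normalized spectral measure of $|\mathbf X|/\delta$ at one of the vectors $\zeta_\pm$ concentrates at $1$. For this vector, $U_3(\mathbf X)\zeta/d_3\approx\mathbf X\zeta/\delta$. Hence $s_3\leq s_1+o(\kappa^2)$.
\end{proof}

\section{The Poisson case}\label{S5}

\begin{theorem}\label{ThP}
Assume $(*)$ and that $V$ occurs in $V\ot V$. Let $B$ be as in Proposition \ref{PropAlg}. Then $G=\Aut^+(B)$, which is monoidally equivalent to $S_{n+1}^+$, or $G$ is monoidally equivalent to $S_{n+1}$.
\end{theorem}

\begin{proof}
Put $N=n+1$. The automorphism $r$ of $B$ has $(-1)$-eigenspace $\C v$, so $\C v+\C v^2$ is an ideal. Thus $B$ has two one-dimensional summands, with units $e_1,e_2$, and $v=\sqrt{N/2}\,(e_1-e_2)$. Put $v'=\sqrt{N/2}\,(e_1+e_2)$.

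\step{1}{The low moments.}
We have $m_2=m_3=1$ and $3\leq m_4\leq6$. By parity, $p_1=p_1(p_2+p_3+p_4)-2p_1p_2p_3p_4$ on $F_4$. With \eqref{nuP} this gives
\[m_4=2\nu_{2,0}+\nu_{1,1}-2n\,h(x^4)=4-\tfrac12\int(y-z)^2d\nu+o(1).\]
If $m_4=3$, then $\dim\Fix(B^{\ot4})=14$, and $G=\Aut^+(B)$ by Proposition \ref{PropFree}. So let $m_4=4$, whence $\int(y-z)^2d\nu\to0$. The character $1+\chi$ of $B=X\bar X$ is positive. Hence
\[\nu_{3,0}-\nu_{1,2}=\tfrac12\int(y-z)^2(y+z)\,d\nu\geq-o(1).\]
Parity on $F_5$ now gives
\[m_5\leq4\nu_{3,0}-2n\,h(x^4\chi)+o(1)=12-2n\,h(x^4\chi)+o(m_5).\]
The tensor $\tau(b_1\cdots b_5)$, restricted to $V$, has squared norm at most $N^4$. Its contraction with four copies of $v$ is $v^4-\tau(v^4)$, of squared norm $\approx N^3/8$. So $n\,h(x^4\chi)\geq\frac18-o(1)$ and $m_5\leq11$. This means $\dim P_4=15$ and $\dim P_5=41+m_5\leq52$.

\step{2}{The crossing.}
We apply Theorem \ref{QT}. The two new summands of $V\ot V$ are large, so the univalent vertex $Q$ lies on the dual graph. Their dimensions are integers with odd sum $N^2-3N+1$. Thus $(d-d')^2\geq1$ and $4dd'\leq(d+d')^2-1$, which forces $\omega=1$.

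Let $Z$ be the uncappable part of $Q$. Univalence means that $(Q\ot1)E_4(Q\ot1)$ is a multiple of $Q\ot1$, where $E_4$ is the Jones projection, and the multiple is determined by $\Tr Q=N-2$. Since $Z$ is rotation invariant, any two copies of $Z$ joined along three consecutive strings reduce to diagrams with at most one copy. The coefficients depend only on $N$.

All of this holds equally for $S_N$ acting on $\C^N$. There the flip of $\C^N\ot\C^N$ is a combination of $Z$ and Temperley--Lieb diagrams. Define $c\in\End_G(B\ot B)$ by the same combination. Consider the relations
\[c=c^*=\rho(c),\quad c^2=1,\quad\mu c=\mu,\quad c(1\ot y)=y\ot1,\quad c(\mu\ot1)=(1\ot\mu)(c\ot1)(1\ot c).\]
They involve at most two copies of $Z$, joined along at least three consecutive strings. So they reduce to relations among Temperley--Lieb diagrams and annular consequences of $Z$, and these diagrams are linearly independent. The relations hold for $S_N$, hence also for $G$.

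\step{3}{The crossing is natural.}
Write $c(v\ot v)=k\,v\ot v+D$ with $D\in v^\perp\ot v^\perp$. By rotation invariance, the compressions of $c$ to $v\ot v^\perp$ and to $v^\perp\ot v$ are $D$ and its transpose. The partial trace of $c$ is $1$, so both have trace $1-k$. The sum of these two spaces is $c$-invariant and has even dimension. So $2(1-k)$ is an even integer. Also $c$ fixes $v\ot v+v'\ot v'\in\mu^*(B)$, so $k\geq0$.

If $k=0$, then $D=v'\ot v'$, and $c$ fixes $v\ot v'$ and $v'\ot v$. The last relation of Step 2, applied to $v\ot v\ot v$, then gives $v^2\ot v=v\ot v'^2$. This is false. Hence $k=1$ and $D=0$.

Thus $c(v\ot y)=by\ot v$ for a unitary $b$. Rotation invariance and $c^2=1$ make $b$ real and symmetric, so $b^2=1$. Therefore $c(v^2\ot y)=y\ot v^2$, and Lemma \ref{LemSym} gives $\Rep G\cong\Rep K$. As $\mu c=\mu$, the algebra $B$ corresponds to $\C^N$. So $K\subset S_N$, and $K$ is $2$-transitive because $V$ is irreducible. The ring homomorphism $\gamma\mapsto\Tr_\gamma(r)$ is evaluation at an element of $K$. This element has $N-2$ fixed points, so $K=S_N$.
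\end{proof}

\section{The Gaussian case}\label{S6}

In this section $G$ is as in Theorem \ref{ThA} and we are in case (G). By \eqref{stein}, \eqref{nuG} and H\"older's inequality, $m_k\leq(k-1)(m_{k-2}+o(m_k))$ for even $k$. Hence $m_k\leq(k-1)!!$ for each fixed even $k$.

\subsection{Vectors of a given type}

We first show that pair partitions reappear asymptotically. For a nonzero fixed vector $\xi$, put
\[Q_{ij}(\xi)=n\|p_ip_j\xi\|^2/\|\xi\|^2=1-\tfrac n2\|(p_i-p_j)\xi\|^2/\|\xi\|^2\in[0,1].\]
These numbers change by $o(1)$ if $\xi$ is replaced by a fixed vector $\xi'\approx\xi$. By H\"older's inequality and \eqref{nuG}, the compression of $p_ip_jp_l$ to $F_k$ has trace $O(n^{-3/2})$ for distinct $i,j,l$. So parity gives
\begin{equation}\label{sum}
\sum_{j\neq i}Q_{ij}(\xi)=1+o(1).
\end{equation}
We say that $\xi$ has \emph{type} $\pi$, for a pair partition $\pi$, if $Q_{ij}(\xi)\to1$ for all pairs of $\pi$. By \eqref{sum}, vectors of different types are asymptotically orthogonal. An element $a\in\End_G(V^{\ot k})$ has type $\sigma\in S_k$ if and only if $\|p_{\sigma(i)}a-ap_i\|^2=o(\|a\|^2/n)$ for all $i$.

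\begin{lemma}\label{LemType}
\begin{itemize}
\item[(a)] Let $\gamma$ be irreducible and $a\in\End_G(V^{\ot k}\ot\gamma)$. If $\|[p_i,a]\|^2=o(\|a\|^2/n)$ for all $i\leq k$, then $a$ is asymptotically a scalar.
\item[(b)] If $a$ has type $\sigma\in S_k$, then $|a|$ is asymptotically a scalar. The permutations which occur as types form a group. Two elements of the same type $\sigma$ are asymptotically proportional.
\end{itemize}
\end{lemma}

\begin{proof}
(a) In operator norm, $\Theta$ is within $O(1/n)$ of the projection onto the trivial summand. So a vector with $Q_{i,i+1}\to1$ asymptotically has a cup at $i,i+1$. Apply this $k$ times, starting at the left end.

(b) Let $r_i$ be $r$ on the $i$-th leg. We apply the inequality $\||a|-|b|\|\leq\sqrt2\|a-b\|$ of \cite{AY} to $b=r_{\sigma(i)}ar_i$. It shows that $|a|$ satisfies the hypothesis of (a). By polar decomposition, $a$ is asymptotically a multiple of a unitary intertwiner. The types of unitaries multiply, and the last claim follows from (a).
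\end{proof}

\subsection{The first crossing}

We use Section \ref{S4} with $H=PG$. Here $\phi$ acts on an irreducible $\gamma$ by $\Tr_\gamma(r)/d_\gamma$, and $\kappa\approx4/n$.

\begin{proposition}\label{PropFirst}
If $PG\neq PO_n^+$, then $m\in\{2,3\}$. Moreover, $L$ is spanned by one self-adjoint element $Z$, whose type pairs opposite points.
\end{proposition}

\begin{proof}
By Proposition \ref{PropFree}, $m\leq4$. It suffices to show that $m\neq4$ and that every sequence of nonzero vectors in $L$ has the stated type. Indeed, Lemma \ref{LemType}(b) then gives $\dim L=1$. For $m=2$ we have $Q_{i,i+1}=o(1)$ on $L$, and \eqref{sum} finishes the proof. So let $m\in\{3,4\}$.

\step{1}{The case without small summands.}
Let $\xi\in L$ be a unit vector, and let $i,j$ be legs at distance $l\leq m$. The expectation of $C_{l-1}$ is that of $(r-\lambda)\ot r^{\ot(l-1)}\ot(r-\lambda)$, and $r-\lambda=2/n-2p$. Hence
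\[\langle C_{l-1}\rangle=\kappa\,(Q_{ij}(\xi)+o(1)).\]
For $l\leq m-2$, the left side is $\phi_{l+1}-2\lambda\phi_l+\lambda^2\phi_{l-1}=o(\kappa)$, so $Q_{ij}\to0$. If $d_{\min}/n^{m-2}\to\infty$, then \eqref{CS} gives the same for $l=m-1$. So $\xi$ has the stated type, and $s_{m-1}\approx\kappa^2$ by \eqref{CS}. This excludes $m=4$, by Proposition \ref{PropFree}.

It remains to rule out a minimal projection $P\in\End_G(V_m)$ of rank $d_P=O(n^{m-2})$.

\step{2}{A small summand gives a double crossing.}
The element $P-(d_P/d_m)1_{V_m}\approx P$ lies in $L$. Label its legs $1,\ldots,m$ and $1',\ldots,m'$. The partial trace of $P$ over the first leg is $(d_P/d_{m-1})1_{V_{m-1}}$. Therefore
\[Q_{1j'}(P)=\frac n{d_P}\Tr(p_1Pp_jP)\leq\|Pp_1P\|_\infty\leq\frac{d_P}{d_{m-1}}\to0 .\]
So $1$ is paired with $m$, and likewise $1'$ with $m'$. For $m=3$, the remaining pair is $\{2,2'\}$. For $m=4$, \eqref{CS} gives $s_2\approx\kappa^2$, hence $s_3=o(\kappa^2)$. Then $Q_{ij}\to0$ for opposite legs, and the remaining pairs are $\{2,2'\}$ and $\{3,3'\}$.

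Thus $\rho(P)$ has the type of a $3$-cycle if $m=3$, and type $(13)(24)$ if $m=4$. Now $(123)$ and $(234)$ generate a group containing $(12)(34)$, and
\[(13)(24)\cdot(24)(35)\cdot(35)(46)=(13)(46).\]
So in both cases some $Y\in\End_G(V^{\ot l}\ot V^{\ot l})$ has type $\sigma\times\sigma$, where $l=m-1$ and $\sigma\in S_l$ reverses the order.

\step{3}{A double crossing gives a character.}
Cut $Y$ between its two tensor factors. This writes $Y$ as a sum of terms $Y_a\ot Y_a'$, contracted along irreducible representations, with the $Y_a'$ orthonormal. For legs $i,j$ of the first factor, $Q_{ij}(Y)$ is a weighted mean of the $Q_{ij}(Y_a)$. Hence some $Y_a:V^{\ot l}\ot\gamma\to V^{\ot l}$ has the same limits of all $Q_{ij}$ as $Y$.

Adjacent legs of its target are unpaired, so we may project the target onto $V_l$. Since $V_l$ is irreducible, we may then take $Y_a$ to be a coisometry onto $V_l$. The projection $Y_a^*Y_a$ has rank $d_l\approx n^l$ and satisfies the hypothesis of Lemma \ref{LemType}(a). So $d_\gamma=1$, and $Y_a$ restricts to a unitary intertwiner $U:V_l\ot\gamma\to V_l$. As $\sigma\neq\mathrm{id}$, the map $U$ is not scalar, so $\gamma$ is nontrivial.

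\step{4}{The contradiction.}
We have $\gamma\subset V^{\ot2l}$. For any reflection in $G$, its $(-1)$-eigenspace in $\gamma$ has dimension at most $\sum_i\Tr(P_\gamma p_i)=2l/n<1$. So all reflections act trivially on $\gamma$, and $G$ is not generated by reflections.

Hence $S_n\subset G$, and $U$ commutes with $S_n$. The operator $U^j$ spans a copy of $\gamma^{-j}$ in $V_l\ot V_l$. So $\gamma$ has finite order $k>1$, the operator $U^k$ is scalar, and $\Tr U^j=0$ for $0<j<k$. The eigenspaces of $U$ thus split $V_l$ into $k$ representations of $S_n$ of equal dimension.

The number $k$ is bounded. The dimensions of the $S_n$-subrepresentations of $V^{\ot l}$ are given by finitely many integer-valued polynomials in $n$. So the polynomial $U_l/k$ is integer-valued. This contradicts $U_2(0)=U_3(1)=-1$.
\end{proof}

\begin{proposition}\label{PropSkein}
If $PG\neq PO_n^+$, then $Z$ generates the planar algebra of a group $K\in\{O_n,Sp_n,U_n\}$, and $m_8=\int_K|\Tr g|^8dg$.
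\end{proposition}

\begin{proof}
The representation $V_m$ has two summands, of dimensions $d$ and $d'$. We have $\Tr Z=0$, and $|Z|$ is asymptotically scalar. So $\Delta:=d-d'=o(n^m)$, and we may normalize $Z$ so that its nonzero eigenvalues tend to $\pm1$. Let $Z_i$ be $Z$ acting on the legs from $i$ on. Products of the $Z_i$ have the expected types.

\step{1}{The skein relation for $m=2$.}
The fourteen reduced diagrams on six points with at most two copies of $Z$ have distinct types. Both $Z_1Z_2Z_1$ and $Z_2Z_1Z_2$ have the remaining type. As $m_6\leq15$, either of them completes the fourteen to a basis. So Theorem \ref{Liu} applies. Its first case is excluded by $m_6=15$. Its third case is excluded because $q^2=(n+i)/(n-i)$ is not a root of unity. We obtain a BMW planar algebra.

\step{2}{The skein relation for $m=3$.}
Here $m_4=2$ and $m_6=6$. Two types in $F_6$ pair $1$ with $4$, so $\nu_{2,2}\geq2-o(1)$. Since $\nu_{4,0}\to2$, we get $\int(y^2-z^2)^2d\nu\to0$.

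For every irreducible $\gamma\subset V^{\ot3}$ we have $n\Tr(P_\gamma p_1p_3)/d_\gamma\to0$. This is clear if $d_\gamma\approx n^3/2$. If $\gamma\cong V$, it is the value of $Q_{13}$ on a Temperley--Lieb vector in $F_4$. Hence $\nu_{1,5}\to0$, and therefore $\nu_{3,3}\to0$. Now \eqref{stein} gives $m_8\leq4\nu_{6,0}+o(1)$, so $m_8\leq24$.

The $22$ diagrams on eight points with at most one $Z$, together with $D=Z_1Z_2$ and $\rho D$, have distinct types. So they form a basis. The vector $\rho^2D$ has the type of $D$. Thus, modulo the $22$ diagrams, $\rho^2D=aD+b\rho D$ with $b\to0$. But $b$ is the trace of $\rho$ on a two-dimensional quotient, hence a sum of two eighth roots of unity. So $b=0$, and Theorem \ref{JLR} gives a HOMFLY-PT planar algebra.

\step{3}{There is no deformation.}
Let $(q,\mathsf r)$ be the parameters, and suppose that $z=q-q^{-1}\neq0$. Then $\mathsf r-\mathsf r^{-1}=az$. In the BMW case $a=\delta-1$, where $\delta=\pm n$ is the loop value in the Dubrovnik normalization. In the HOMFLY-PT case $a=n$. Taking the traces of the crossing and of its inverse gives
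\[(q+q^{-1})\Delta=\pm(\mathsf r+\mathsf r^{-1})\,b,\]
with $b=a$ in the first case and $b=n^2$ in the second. Squaring yields
\[z^2=\frac{4(\Delta^2-b^2)}{a^2b^2-\Delta^2}.\]
This number is rational and tends to $0$.

On the other hand, $q$ is a root of unity or $\mathsf r=\pm q^j$ for an integer $j$. For HOMFLY-PT this is part of Theorem \ref{JLR}. For BMW, the Markov trace would otherwise be nondegenerate \cite{We2}, giving $(2k-1)!!\leq n^{2k}$ for all $k$. If $\mathsf r=\pm q^j$, then $(q^j-q^{-j})/(q-q^{-1})=\pm a$ is a monic equation for $q$. So $z^2$ is an algebraic integer, a contradiction.

Hence $z=0$. We obtain the planar algebra of $U_n$, or the semisimple quotient of the Brauer algebras with $\delta=\pm n$. By \cite{We1}, the latter belongs to $O_n$ or $Sp_n$, unless $\delta=-n$ is odd. In that case its principal graph has norm $n+2>n$, which is impossible. Finally, the bounds $m_8\leq105$ and $m_8\leq24$ are attained by $K$.
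\end{proof}

\subsection{Naturality of the crossing}

So far $PG$ is only a quantum subgroup of a twist of $PK$. Such a quantum subgroup need not be a twist of a subgroup. We use the reflection once more.

\begin{proposition}\label{PropNat}
If $PG\neq PO_n^+$, then $\Rep PG\cong\Rep K'$ for a closed subgroup $K'\subset PK$, and $V\ot V$ corresponds to the adjoint representation on $M_n$.
\end{proposition}

\begin{proof}
Since $K\subset U_n$, Proposition \ref{PropSkein} gives unitary tensor functors $\Rep PU_n\to\Rep PK\to\Rep PG$. Let $B_j$ be the image of the algebra $M_n^{\ot j}$. These are C$^*$-algebras $M_n=B_1\subset B_2\subset B_3$ of dimension $n^{2j}$, with their canonical traces. The flips give self-adjoint unitaries $R=R_1\in B_2$ and $R_2\in B_3\cap B_1'$ satisfying the braid relation. The partial traces $T_j:B_j\to B_{j-1}$ satisfy
\begin{equation}\label{pt}
T_{j+1}(R_j)=1,\qquad T_{j+1}(R_jaR_j)=T_j(a)\quad(a\in B_j).
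\end{equation}
The reflection acts on $B_j$ by an automorphism of trace $(n-2)^{2j}$, and it fixes the $R_i$.

We will find a nontrivial projection $b_0\in B_1$ such that $Rb_0R$ commutes with $B_1$. This suffices. Indeed, let $c$ be the image of the flip of $M_n\ot M_n$. The isomorphism $a\ot b\mapsto aRbR$ of $B_1\ot B_1$ with $B_2$ sends $c(b\ot a)$ to $RbRa$. So $c(b_0\ot a)=a\ot b_0$, and Lemma \ref{LemSym} applies by primitivity. The functor $\Rep PK\to\Rep PG$ is then symmetric and dominant, so it is restriction to a closed subgroup.

\step{1}{The algebras $B_j$ are matrix algebras.}
Write $B_2=M_n\ot B'$ with $B'=\bigoplus M_{n_i}$ and $\sum n_i^2=n^2$. Then $T_2=\mathrm{id}\ot\Tr'$ with $\Tr'=\sum\frac{n_i}n\Tr_i$. By \eqref{pt}, the entries $R_{ab}\in B'$ form an orthonormal basis for $\Tr'$, and $\sum_aR_{aa}=1$. The reflection acts on $B'$ with a $(-1)$-eigenspace of dimension $2n-2$. There are three kinds of blocks.
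\begin{itemize}
\item Blocks which it does not preserve. Their total dimension is at most $4n-4$.
\item Blocks on which it is trivial. There $R$ commutes with $p\ot1$, so $R_{vv}$ is unitary. As $\Tr'(R_{vv}^2)=1$, their total dimension is at most $n$.
\item Blocks on which it is $\Ad(1-2P_J)$, for a subspace $J$ of dimension $1\leq f\leq n_i/2$.
\end{itemize}
So a block of the third kind exists. There $R$ preserves $(v\ot J^\perp)\oplus(v^\perp\ot J)$. Hence it maps a subspace of $v^\perp\ot J$ of dimension at least $nf-n_i$ into $v^\perp\ot J$. By orthonormality, the compression of $R$ to $\C^n\ot J$ has squared norm $f^2n/n_i$. Thus $nf(n_i-f)\leq n_i^2$, which forces $n_i\geq n-1$.

If $n_i=n-1$, this block accounts for at least $2n-4$ dimensions of the $(-1)$-eigenspace. The other blocks then have total dimension at most $n+4<2n-1$, which is absurd. So $B'=M_n$ and $f=1$.

By \eqref{pt}, the same argument applies to $B_2\cap B_1'\subset B_3\cap B_1'$ and $R_2$. Thus $B_3=M_n^{\ot3}$, with $R_1=R\ot1$ and $R_2=1\ot R'$. After a choice of bases, $R$ and $R'$ commute with $r\ot r$.

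\step{2}{The action of $R$ near $v$.}
By orthonormality of the entries, the relations \eqref{pt} for $R$ hold for the partial trace over either leg. Put $k=\langle R(v\ot v),v\ot v\rangle$. The compressions of $R$ to $v\ot v^\perp$ and to $v^\perp\ot v$ both have trace $1-k$ and squared norm $1-k^2$. The trace of $R$ on $E$ is an even integer, so $k\in\{0,1\}$. If $k=1$, then $R(v\ot\C^n)=\C^n\ot v$, and we take $b_0=p$.

Let $k=0$. The fixed space of $R$ in $E$ has dimension $n$, so it meets both summands of $E$. Thus $R$ fixes $a\ot v$ and $v\ot b$ for some unit vectors $a,b\perp v$. The two compressions are then projections of rank one. Therefore
\[R(v\ot J_b)=J_a\ot v,\qquad\text{where }J_a=\{v,a\}^\perp .\]
The relation $T_2(R(p\ot1)R)=1$ and its mirror image determine the two reduced densities of $R(v\ot v)$. After adjusting a phase, $R(v\ot v)=a\ot b$. The same description holds for $R'$, with vectors $a',b'$. Indeed, $R_1$ and $R_2$ are conjugate by a unitary commuting with $r^{\ot3}$, so $R$ and $R'$ have the same trace on $E$.

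\step{3}{The braid relation.}
Apply both sides of the braid relation to $v\ot v\ot v$, and compare the components in $v^\perp\ot v\ot v^\perp$. This gives $a\ot v\ot y=y'\ot v\ot b'$. Here $y'\in J_a$, and $v\ot y=R'(b_1\ot v)$ for the component $b_1$ of $b$ orthogonal to $a'$. So $y=0$, and $b$ is a multiple of $a'$.

Next let $y\in J_{b'}$. Then $R_2R_1R_2(v\ot v\ot y)=y'\ot a'\ot b'$, where $y'$ runs through $J_a$ as $y$ varies. The braid relation gives $R_1(y'\ot a'\ot b')=a\ot R'(b\ot y)$. Hence $R(J_a\ot b)\subset a\ot\C^n$. Together with Step 2, this shows
\[R\big(\C^n\ot\mathrm{span}(v,b)\big)=\mathrm{span}(v,a)\ot\C^n .\]
We take for $b_0$ the projection onto $\mathrm{span}(v,a)$.
\end{proof}

\section{The classification}\label{S7}

\begin{proof}[Proof of Theorem \ref{ThA}]
We apply Proposition \ref{PropDich}. In case (P), Lemma \ref{LemEps} and Theorem \ref{ThP} show that $PG$ is monoidally equivalent to $S_{n+1}^+$ or to $S_{n+1}$. In case (G), either $PG=PO_n^+$ or Propositions \ref{PropSkein} and \ref{PropNat} apply. The preimage of $K'$ in $K$ then has the same eighth moment as $K$. By Theorem \ref{GT}, the group $K'$ is $PU_n$, $PSp_n$, $PO_n$ or $PSO_n$. Examples are given in Remark \ref{RemEx}.
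\end{proof}

For the other two proofs we need an observation. Let $V$ be irreducible, and let $\beta\subset M_n$ be a subrepresentation with orthonormal basis $(b_a)$. Then $\sum b_ab_a^*=\sum b_a^*b_a=d_\beta/n$. The rotation of $P_\beta$ by one point is the map $y\mapsto\sum\bar b_ay\bar b_a^*$. Up to the factor $d_\beta/n$, it is a unital trace-preserving completely positive map. Its fixed space is the commutant of $\bar\beta\cup\bar\beta^*$, which is therefore invariant. If $\beta=A$ is a unital $*$-subalgebra, this map is a conditional expectation. Comparing Hilbert--Schmidt norms then gives
\begin{equation}\label{comm}
\dim A\cdot\dim\bar A'=n^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{ThC}]
The summands of $\C^N$ on which the transposition $r$ is trivial generate a proper invariant $*$-algebra, so they consist of scalars. As $r$ is a reflection, $V=\C^N\ominus\C1$ is irreducible. The compressions to $V$ of the minimal projections of $\C^N$ span a copy of $\C\oplus V$ in $\End(V)$, and they generate $\End(V)$ as an algebra.

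We check $(*)$. Suppose $f_\beta=0$ for a nonzero $\beta\perp1$. Then the operator $A$ in the proof of Proposition \ref{PropDich} equals $(d_\beta/n)p$. So $p$ lies in a commutant as above, which is a proper invariant subalgebra. An invariant subspace containing $p$ contains the support of $\Theta$. As $\theta_V=\frac12$, this subalgebra contains every copy of $V$, a contradiction.

So Theorem \ref{ThP} applies. In its first case, $G$ has the same moments as $S_N^+$, and therefore $G=S_N^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThB}]
Let $e=n^{-1/2}(1,\ldots,1)$. If $V$ is reducible, then $V=\C e\oplus e^\perp$, so $G\subset B_n^{\#+}$. On $e^\perp$, the group $S_n$ is already primitive by \eqref{comm}, and $S_{n-1}$ acts by its permutation representation. This is case (i).

Let $V$ be irreducible and $G$ not primitive. By \eqref{comm} there is an invariant subalgebra $A$ with $1<\dim A\leq n$. As a representation of $S_n$, it is either $\C1\oplus\C ee^*$ or a permutation representation of dimension $n$. The first contradicts $\sum b_ab_a^*\in\C1$.

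So $S_n$ acts faithfully on $A$. The alternating group has no nontrivial action on fewer than $n$ blocks, and no nontrivial projective representation of dimension at most $\sqrt n$. Hence $A\cong\C^n$, and $S_n$ permutes its minimal projections naturally. It follows that $A$ is the conjugate of the diagonal algebra by $1+(z-1)ee^*$, for some $|z|=1$.

The algebra $\bar A=\bar A'$ is invariant too. If $z$ is not real, then $A+\bar A$ contains the matrices $ee^*D-Dee^*$ with $D$ diagonal of trace zero. They form a space of dimension $n-1$, whose unit vectors $b$ satisfy $\|be\|^2=\frac12$. But $\sum\|b_ae\|^2\leq2$ for an orthonormal basis of $A+\bar A$. So $z=\pm1$.

After conjugation, $G$ thus preserves the diagonal algebra, which means $G\subset H_n^+$. By Theorem \ref{ThC}, the quantum permutation group generated by $(u_{ij}^2)$ is $S_n^+$ or has order $n!$. In the second case it equals $S_n$.
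\end{proof}

In that last case, $G$ is a quantum subgroup of the square commuting quantum group $H_n^\diamond$ of \cite{RW}.

\begin{remark}\label{RemEx}
Six cases of Theorem \ref{ThA} are realized by homogeneous quantum groups. These are $O_n^+$, $O_n$, the half-liberation $O_n^*$ with $PO_n^*=PU_n$ \cite{BV}, the anticommutative twist of $SO_n$, and $S_{n+1}^+$ and $S_{n+1}$ acting on $\C^{n+1}\ominus\C$. They are primitive by \eqref{comm}.

For the symplectic case, write $\C^n$ as a sum of planes $W_1,\ldots,W_{n/2}$. Put $R(y\ot z)=i\,\mathrm{sgn}(a-b)\,z\ot y$ for $y\in W_a$, $z\in W_b$ and $a\neq b$. On $W_a\ot W_a$, let $R$ be the reflection along the $O_2$-fixed vector. Then $R=R^*=R^{-1}=-\rho(R)$, the braid relation holds, and $R$ acts by $-1$ on the cup. Up to a sign twist of the duality, these are the Brauer relations with $\delta=-n$. So the quantum subgroup of $O_n^+$ defined by the intertwiner $R$ has the fusion rules and the planar algebra of $Sp_n$. It is primitive by \eqref{comm} and contains $O_2^{n/2}$. Every nontrivial full tensor subcategory of its representations contains $V\ot V$, so it is generated by reflections.
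\end{remark}

\begin{remark}
Apart from Step 4 of Proposition \ref{PropFirst}, the proof of Theorem \ref{ThA} uses only that $G$ is primitive and contains one reflection. We do not know whether this weaker hypothesis suffices.
\end{remark}

\end{document}
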